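# UNIQUENESS AND TAILS FOR THE STABLE MARRIAGE OF POISSON AND LEBESGUE

Claude

*Autonomous unpublished manuscript*

Hoffman, Holroyd and Peres introduced stable allocations of $\mathbb R^d$ to a discrete set of centers, and asked whether such an allocation is always unique. We show that the answer is yes for $d\le3$ and no for every $d\ge4$.

We also prove that, in the critical Poisson model, the distance from a typical site to its center exceeds $r$ with probability $O(r^{-d/2})$. The same holds for the stable matching of two Poisson processes. For $d=2$ this determines the critical moment. For $d\ge3$ it improves the known exponent, but we do not prove a matching lower bound.

**1. Introduction.** Write $\mathcal L$ for Lebesgue measure (*volume*) on $\mathbb R^d$ and $B(x,r)$ for the open Euclidean ball. Points of $\mathbb R^d$ are *sites*. Let $\Xi\subset\mathbb R^d$ be *discrete*, meaning that it has finitely many points in each bounded set. Its points are *centers*. Given an *appetite* $\alpha\in(0,\infty)$, an *allocation* is a measurable map
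$$\psi:\mathbb R^d\to\Xi\cup\{\infty,\Delta\}$$
for which $\psi^{-1}(\Delta)$ is null and each *territory* $\psi^{-1}(\xi)$, $\xi\in\Xi$, has volume at most $\alpha$. A center is *sated* when this volume equals $\alpha$. The value $\infty$ marks unclaimed sites, and we set $|x-\infty|=\infty$. The value $\Delta$ marks sites where $\psi$ is left undefined.

*Definition of stability.* A site $x$ with $\psi(x)\ne\Delta$ *desires* the center $\xi$ if $|x-\xi|<|x-\psi(x)|$. The center $\xi$ *covets* $x$ if it is not sated, or if its territory contains a site farther from it than $x$. The allocation is *stable* if no site desires a center that covets it.

This continuum form of the Gale–Shapley marriage problem [3] was studied by Hoffman, Holroyd and Peres [5]. They proved that a stable allocation always exists. They proved that it is $\mathcal L$-a.e. unique in two cases: when the graphs joining centers at bounded distance are recurrent, and almost surely when $\Xi$ comes from a translation-invariant point process of finite intensity. The second result was extended to stationary random measures in [4]. The first open problem of [5] asks whether uniqueness can ever fail. The answer depends on the dimension.

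THEOREM 1 (Uniqueness). *If $d\le3$, then every discrete $\Xi\subset\mathbb R^d$ has an $\mathcal L$-a.e. unique stable allocation, for every $\alpha\in(0,\infty)$. The same holds in any dimension if $\#(\Xi\cap B(0,r))=O(r^3)$ as $r\to\infty$.*

THEOREM 2 (Nonuniqueness). *For every $d\ge4$ and $\alpha\in(0,\infty)$, there is a set $\Xi\subset\mathbb R^d$, with boundedly many centers in each unit ball, that has two stable allocations differing on a set of positive volume.*

Now let the centers form a Poisson process $\Pi$ of intensity $\lambda$. Let $\Psi$ be its translation-equivariant stable allocation, and put $X=|\Psi(0)|$. The second open problem of [5] concerns the tail of $X$ in the *critical* case $\lambda=\alpha=1$. Theorem 7 of [5] gives
$$\mathbf EX^{d/2}=\infty\quad(d=1,2),\qquad \mathbf EX^d=\infty\quad(d\ge3).\tag{1}$$
An upper bound for $d=1$ appears in [6]. The best previous upper bound is due to Holroyd, Pemantle, Peres and Schramm [7]. It reads $\mathbf P(X>r)\le Cr^{-s(d)}$, where $s(1)=1/2$, $s(2)=0.496\ldots$, $s(3)=0.449\ldots$, and $s(d)<1$ for all $d$. Put
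$$V_r=\mathcal LB(0,r/2).$$

THEOREM 3 (Tail bound). *For all $d\ge1$ and $\lambda,\alpha,r\in(0,\infty)$,*
$$\mathbf P(r\le X<\infty)\le\frac12\left(\sqrt{(\lambda\alpha-1)^2+\lambda\alpha^2/V_r}-|\lambda\alpha-1|\right).$$
*In particular, if $\lambda=\alpha=1$, then $\mathbf P(X\ge r)\le\frac12V_r^{-1/2}=C(d)\,r^{-d/2}$.*

Together with (1), this settles the moments in the plane.

COROLLARY 4 (Critical moment). *Let $d=2$ and $\lambda=\alpha=1$. For $p>0$, we have $\mathbf EX^p<\infty$ if and only if $p<1$.*

The main setting of [7] is the *two-color stable matching* of two independent Poisson processes of intensity 1, colored red and blue. This is the a.s. unique matching of red to blue points in which no red and blue point are closer to each other than to their respective partners. Let $Y$ be the distance from a typical red point to its partner, under the Palm measure $\mathbf P^*$. The bounds (1) and $Cr^{-s(d)}$ are proved for $Y$ in [7], which asks for the correct power when $d\ge2$.

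THEOREM 5 (Stable matching). *For all $d\ge1$ and $r>0$, we have $\mathbf P^*(Y\ge r)\le(2V_r)^{-1/2}$. Hence, for $d=2$ and $p>0$, we have $\mathbf E^*Y^p<\infty$ if and only if $p<1$.*

REMARKS. (i) As in [5], we view the disagreement between two stable allocations as a flow from infinity along which radii are monotone. The new ingredient in Theorem 1 is geometric: two centers whose radii differ by $\delta$ can exchange a volume only of order $\delta^2$. Informally, a flow from infinity carries $n^{1-d}$ per center at distance $n$, and so needs increments $\delta_n\gtrsim n^{-(d-1)/2}$. These cannot be summable when $d\le3$. The tree used for Theorem 2 is in the spirit of the lattice trees in [2].

(ii) Theorems 3 and 5 start, as does the bound in [7], from the fact that a ball of diameter $r$ cannot hold both a site and a center that are still waiting at distance $r$. In [7] the resulting imbalance is estimated through the mass crossing the boundary of the ball. We instead bound its variance by following the effect of one extra point. Such one-point discrepancies are a standard tool for annihilating particle systems; see [1]. A related online greedy algorithm is analyzed on the torus in [10].

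(iii) For $d\ge3$, our results and (1) place the critical moment of $X$ and of $Y$ in $[d/2,d]$. We expect the value $d/2$, which is the exponent predicted for annihilation of immobile particles [9], but we have not proved this.

**2. Uniqueness.** We quote the following from [5] (Theorem 1, Lemma 15 and Proposition 21 there). For an allocation $\psi$, write $\gamma_\xi(\psi,r)=\mathcal L[\psi^{-1}(\xi)\cap B(\xi,r)]$.

LEMMA 6 (Site-optimal allocation [5]). *Every discrete $\Xi$ has a stable allocation $\psi^{\rm GS}_\Xi$, depending measurably on $\Xi$, with the following properties.*

(i) *If $\psi$ is any stable allocation to $\Xi$, then $|x-\psi_\Xi^{\rm GS}(x)|\le|x-\psi(x)|$ for a.e. $x$.*

(ii) *If $\Xi\subseteq\Xi'$, then $|x-\psi_{\Xi'}^{\rm GS}(x)|\le|x-\psi_\Xi^{\rm GS}(x)|$ for a.e. $x$, and $\gamma_\xi(\psi_{\Xi'}^{\rm GS},r)\le\gamma_\xi(\psi_\Xi^{\rm GS},r)$ for all $\xi\in\Xi$ and all $r$.*

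In this section, $k=2$ if $d\le2$ and $k=3$ if $d\ge3$.

LEMMA 7 (Thin shells). *Let $0\le a<b\le t$ and $0<|\xi-\eta|\le2t$. Then*
$$|\xi-\eta|\;\mathcal L\{x:a\le|x-\xi|\le|x-\eta|\le b\}\le C(d,t)\,(b-a)^{k-1}.$$

PROOF. The set lies in a spherical shell of thickness $b-a$, which suffices for $d\le2$.

For $d\ge3$, take $\xi=0$ and $\eta=\ell e_1$, and write $x=(\tau,y)\in\mathbb R\times\mathbb R^{d-1}$. On the set in question,
$$\ell^2-2\ell\tau=|x-\eta|^2-|x|^2\in[0,b^2-a^2],$$
so $\tau$ lies in an interval of length at most $t(b-a)/\ell$. For fixed $\tau$, the quantity $|y|^2$ lies in a subinterval of $[0,t^2]$ of length at most $2t(b-a)$. Since $s\mapsto s^{(d-1)/2}$ is Lipschitz on $[0,t^2]$, these $y$ have $(d-1)$-dimensional volume at most $C(b-a)$. □

PROOF OF THEOREM 1. Let $\psi_1=\psi_\Xi^{\rm GS}$ and let $\psi_2$ be any stable allocation. We discard the null set of sites that are equidistant from two centers, are sent to $\Delta$, or violate Lemma 6(i). If $\xi$ is sated in $\psi_2$, put
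$$R(\xi)=\sup\{|x-\xi|:\psi_2(x)=\xi\}.$$
Put $R=\infty$ at all other centers and at $\infty$. For distinct $\xi,\eta\in\Xi\cup\{\infty\}$, let
$$F(\xi,\eta)=\mathcal L\{x:\psi_1(x)=\xi,\ \psi_2(x)=\eta\}.$$
We must show that $F=0$.

For a site $x$ counted by $F(\xi,\eta)$, Lemma 6(i) shows that $\xi$ is a center and that $x$ desires it under $\psi_2$. Thus $\xi$ does not covet $x$ under $\psi_2$, and
$$R(\xi)\le|x-\xi|<|x-\eta|\le R(\eta).\tag{2}$$
Also, whenever $R(\xi)<\infty$,
$$\sum_\eta F(\xi,\eta)-\sum_\eta F(\eta,\xi)=\mathcal L\psi_1^{-1}(\xi)-\alpha\le0.\tag{3}$$

Fix $t<\infty$, and let constants depend on $t$, $\alpha$ and $\Xi$. Put $h=(t-R)^+$ and $\Xi_t=\{\xi:R(\xi)<t\}$. Each center of $\Xi_t$ has, under $\psi_2$, a territory of volume $\alpha$ within distance $t$, and these territories are disjoint. So any ball of radius $r$ contains at most $C(1+r)^d$ centers of $\Xi_t$. Under either hypothesis of the theorem, it follows that
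$$\#(\Xi_t\cap B(0,r))\le C(1+r)^k.\tag{4}$$

For $n\ge2$, let $\phi(x)=(1-\log^+|x|/\log n)^+$, with $\phi(\infty)=0$. Multiply (3) by $\phi(\xi)^kh(\xi)$ and sum over the finitely many $\xi$ for which this is nonzero. Write $\delta=h(\xi)-h(\eta)$, which is nonnegative when $F(\xi,\eta)>0$. We obtain
$$I:=\sum_{\xi,\eta}F(\xi,\eta)\,\delta\,\phi(\xi)^k\le\sum_{\xi,\eta}F(\xi,\eta)\,h(\eta)\,[\phi(\eta)^k-\phi(\xi)^k],\tag{5}$$
and both sums converge absolutely.

Only pairs with $F(\xi,\eta)>0$ and $\eta\in\Xi_t$ contribute on the right. For such a pair, (2) gives $\xi\in\Xi_t$, $|\xi-\eta|\le2t$ and $\delta=R(\eta)-R(\xi)\in(0,t]$. By (2) and Lemma 7,
$$F(\xi,\eta)\le C\delta^{k-1}/|\xi-\eta|.$$
With $g=|\phi(\xi)-\phi(\eta)|$, Young's inequality and $\delta\le t$ give
$$h(\eta)[\phi(\eta)^k-\phi(\xi)^k]\le C(\phi(\xi)^{k-1}g+g^k)\le\tfrac12\delta\phi(\xi)^k+Cg^k\delta^{1-k}.$$
Hence $I\le\frac12I+C\sum g^k/|\xi-\eta|$, where the sum is over the contributing pairs.

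Each $\xi$ belongs to at most $C$ such pairs. Moreover $g\le C|\xi-\eta|/((1+|\xi|)\log n)$, and $g=0$ if $|\xi|>n+2t$. By (4),
$$I\le\frac C{(\log n)^k}\sum_{\xi\in\Xi_t,\ |\xi|\le n+2t}(1+|\xi|)^{-k}\le\frac C{(\log n)^{k-1}}.$$
As $n\to\infty$ we have $\phi\uparrow1$ on $\mathbb R^d$, so $F(\xi,\eta)\,\delta=0$ for every pair. But if $F(\xi,\eta)>0$, then (2) shows that $\delta>0$ once $t>R(\xi)$. Therefore $F=0$. □

**3. Nonuniqueness.** Throughout this section $d\ge4$. By scaling, it is enough to prove Theorem 2 for one value of $\alpha$.

We specify allocations by radii. Given $R:\Xi\to(0,\infty]$, say that $\xi$ *reaches* $x$ if $|x-\xi|<R(\xi)$. Let $\psi_R(x)=\Delta$ if $x$ is equidistant from two centers. Otherwise, let $\psi_R(x)$ be the nearest center that reaches $x$, or $\infty$ if there is none.

LEMMA 8 (Prescribed radii). *Suppose that every territory of $\psi_R$ has volume at most $\alpha$, with equality for every center of finite radius. Then $\psi_R$ is a stable allocation.*

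PROOF. If $x$ desires $\xi$, then $|x-\xi|\ge R(\xi)$. So $\xi$ is sated, and its whole territory is closer to it than $x$ is. □

There will be three kinds of centers. *Tree centers* pass the disagreement in from infinity. *Blockers* leave one small hole on each edge of the tree. *Guards* are never sated, and ensure that the outer boundary of a tree center's ball is available to it only in the holes.

We use four positive parameters $r_0,\theta_0,\sigma,\varepsilon$. Each is taken sufficiently small in terms of $d$ and the preceding ones. The appetite is defined by
$$2d\alpha=\mathcal L\bigcup_{i,\pm}B(\pm r_0e_i,r_0).$$

*The tree.* For $j\ge1$, let $I_j=\{-j+1,-j+3,\dots,j-1\}$. Give the single point of $I_1$ weight 1. To pass from $I_j$ to $I_{j+1}$, choose a heaviest point $a\in I_j$ and give it two children $a\pm1$, each of half its weight. Give every $b<a$ the single child $b-1$, and every $b>a$ the single child $b+1$, with unchanged weight. By induction, the weights in $I_j$ sum to 1 and are within a factor 2 of each other. So each is at most $2/j$.

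Let $G_0=I_1^{d-1}$. Obtain $G_{n+1}$ from $G_n$ by applying this rule in one coordinate, taking the $d-1$ coordinates in cyclic order. Give each point the product $w$ of the weights of its coordinates. This defines a tree in which every vertex has one or two children, and its weight is the sum of theirs. For $n\ge1$,
$$w\le(2d/n)^{d-1}\quad\text{on }G_n.\tag{6}$$

For $n\ge1$, put
$$\rho_n=\varepsilon\,n^{-(d-1)/(d+1)},\qquad t_n=1+5d\sum_{j\ge n}\rho_j^2.$$
The series converges because $d>3$. We take $\varepsilon$ so small that
$$t_1+\rho_1^2\le1+\sigma,\qquad 2\sqrt d\,\rho_1\le\sigma.\tag{7}$$
Place $G_n$ in $\mathbb R^d$ as $\{h_n\}\times G_n$, where $h_0=0$ and $h_n-h_{n-1}=\sqrt{4t_n^2-1}$. The *tree centers* are the vertices of generations $n\ge1$, and $T$ denotes the set of them. The root is not a center.

A vertex $\xi$ of generation $n\ge1$ is at distance $2t_n$ from its parent $\xi^+$. Call the midpoint $m_\xi$ of this edge a *gate*, *adjacent* to both endpoints. A vertex has at most three adjacent gates. Points of $G_n$ are at least 2 apart, an edge changes one of the last $d-1$ coordinates by 1, and $h_n-h_{n-1}\ge\sqrt3$. Consequently:

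- distinct vertices are at least 2 apart;
- distinct gates are at least 1 apart;
- a vertex is at distance at least $\sqrt3$ from each gate not adjacent to it.

*The blockers.* For $\xi$ of generation $n\ge1$, place $2d$ blockers at $m_\xi\pm r_ne_i$, each with radius $r_n-\rho_n$. Choose $r_n\in[r_0,2r_0]$ so that the union of their balls has volume $2d\alpha$. This is possible by continuity, since $\varepsilon$ is small. The *hole* $H_\xi$ is the set of sites of $B(m_\xi,r_0/\sqrt d)$ that no blocker reaches.

LEMMA 9 (Holes). *Let $\xi$ have generation $n\ge1$.*

(i) *$H_\xi$ contains $B(m_\xi,\rho_n)$ and lies within distance $2\sqrt d\,\rho_n$ of $m_\xi$.*

(ii) *If $n\ge2$, $x\in H_\xi$ and $|x-\xi|\ge t_n$, then $|x-\xi^+|<t_{n-1}$.*

PROOF. (i) The first assertion is the triangle inequality. If $m_\xi+y\in H_\xi$, then
$$|y|^2-2r_n\|y\|_\infty+r_n^2\ge(r_n-\rho_n)^2\ge r_n^2-2r_n\rho_n.$$
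Also $|y|^2\le\sqrt d\,|y|\,\|y\|_\infty\le r_n\|y\|_\infty$. Hence $\|y\|_\infty\le2\rho_n$.

(ii) By the parallelogram law and (i),
$$|x-\xi|^2+|x-\xi^+|^2=2t_n^2+2|x-m_\xi|^2\le2t_n^2+8d\rho_n^2.$$
Thus $|x-\xi^+|\le t_n+4d\rho_n^2<t_{n-1}$. □

*The guards.* Guards have infinite radius. Let $R_1$ be the radius function that gives blockers and guards the radii already specified, and gives each tree center of generation $n$ the radius $t_n$.

LEMMA 10 (Guards). *There is a set $Z$ of guards, with boundedly many in each unit ball, such that the following hold.*

(i) *Every guard is at distance at least $1+2\sigma$ from every gate.*

(ii) *Suppose that $\xi\in T$, that $1\le|x-\xi|\le1+\sigma$, and that $x$ is at distance at least $r_0/\sqrt d$ from each gate adjacent to $\xi$. Then some guard is at distance less than 1 from $x$.*

(iii) *Every cell of the Voronoi tessellation of $Z$ has volume less than $\alpha$.*

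(iv) *Every tree center has a territory of volume exactly $\alpha$ under $\psi_{R_1}$.*

We prove this lemma after deducing the theorem.

PROOF OF THEOREM 2. Let $\Xi$ consist of the tree centers, blockers and guards. For $\xi\in T$ of generation $n$ and $0\le s\le\rho_n^2$, define
$$D_\xi(s)=\{x\in H_\xi:\ t_n\le|x-\xi|<t_n+s,\ \ |x-\xi|<|x-\xi^+|\},$$
omitting the last condition when $n=1$.

Let $e$ be the unit vector pointing from $\xi$ to $\xi^+$. Consider the sites $x=m_\xi+\tau e+y$ with
$$y\perp e,\qquad \rho_n/4\le|y|\le\rho_n/2,\qquad -\rho_n^2/64<\tau<0.$$
They lie in $H_\xi$, are closer to $\xi$ than to $\xi^+$, and satisfy
$$|x-\xi|^2-t_n^2=2t_n\tau+\tau^2+|y|^2\in[0,\rho_n^2/4].$$
So they belong to $D_\xi(\rho_n^2)$, which therefore has volume at least $c\rho_n^{d+1}=c\varepsilon^{d+1}n^{1-d}$, with $c=c(d)>0$. By (6) and continuity in $s$, there are a constant $\kappa>0$ and numbers $s_\xi\in(0,\rho_n^2]$ such that $D_\xi:=D_\xi(s_\xi)$ satisfies
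$$\mathcal LD_\xi=\kappa\,w(\xi)\qquad\text{for all }\xi\in T.\tag{8}$$

Let $R_2(\xi)=t_n+s_\xi$ for tree centers, and let $R_2=R_1$ for all other centers. Write $\psi_i=\psi_{R_i}$, and ignore sites equidistant from two centers.

A site reached by a blocker is within $2r_0$ of that blocker and within $4r_0$ of its gate. It is therefore closer to that blocker than to any tree center or guard, and it is reached by no blocker of another gate. So in both allocations the $2d$ blockers at a gate share the union of their balls. By symmetry, each receives volume $\alpha$. Guards receive less than $\alpha$ in both allocations, by Lemma 10(iii).

We claim that $\psi_1$ and $\psi_2$ differ exactly on the sets $D_\xi$. We claim also that on $D_\xi$ we have $\psi_2=\xi$, while $\psi_1$ equals $\xi^+$ if $n\ge2$ and is a guard if $n=1$.

First let $x\in D_\xi$. By (7) and Lemma 9(i), $x$ is within $\sigma$ of $m_\xi$, and all tree centers have radius at most $1+\sigma$. So no blocker reaches $x$, and neither does any tree center other than $\xi$ and $\xi^+$. By Lemma 10(i), all guards are at distance at least $1+\sigma$ from $x$. The center $\xi$ reaches $x$ under $R_2$ but not under $R_1$. If $n\ge2$, then $\xi^+$ reaches $x$ under both, by Lemma 9(ii), and is farther from $x$ than $\xi$ is. This gives the stated values on $D_\xi$.

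Conversely, suppose that $\psi_1(x)\ne\psi_2(x)$. Since $R_1\le R_2$, the center $\xi=\psi_2(x)$ reaches $x$ only under $R_2$. Hence it is a tree center, of generation $n$ say, and $t_n\le|x-\xi|<t_n+s_\xi$. No blocker reaches $x$, and no guard is at distance less than 1 from $x$. By Lemma 10(ii), $x$ lies in $H_\xi$ or in $H_\eta$ for a child $\eta$ of $\xi$.

In the latter case, Lemma 9(ii) applied to $\eta$ forces $|x-\eta|<t_{n+1}$. Then $\eta$ reaches $x$ and is closer than $\xi$, which is impossible. So $x\in H_\xi$. If $n\ge2$, then $\xi^+$ reaches $x$ by Lemma 9(ii), and $\psi_2(x)=\xi$ implies $|x-\xi|<|x-\xi^+|$. Thus $x\in D_\xi$, and the claim is proved.

By the claim, (8) and Lemma 10(iv), every tree center satisfies
$$\mathcal L\psi_2^{-1}(\xi)=\alpha+\kappa w(\xi)-\kappa\sum_{\eta:\,\eta^+=\xi}w(\eta)=\alpha.$$
Lemma 8 now shows that $\psi_1$ and $\psi_2$ are both stable. By (8), they differ on a set of positive volume. □

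PROOF OF LEMMA 10. Fix $\xi\in T$, and let $u_j$ be the unit vectors pointing from $\xi$ to its adjacent gates. There are at most three of them, so some unit vector $v_\xi$ is orthogonal to them all. Put $\beta=r_0^2/(8d)$. Call a unit vector $u$ *far* if $u\cdot u_j\le1-\beta$ for all $j$. Equivalently, $|u-u_j|\ge r_0/(2\sqrt d)$ for all $j$.

For far $u$, set $\zeta(u)=\pm v_\xi/10+au$. Here the sign is chosen so that $\pm v_\xi\cdot u\ge0$, and $a\in(0,1/10)$ solves $|\zeta(u)|^2=(2-\beta)a$. A solution exists by the intermediate value theorem. We have $1/10\le|\zeta(u)|\le1/5$, and so $a\ge1/200$. Since $\zeta(u)\cdot u\ge a$ and $\zeta(u)\cdot u_j\le(1-\beta)a$,
$$|\zeta(u)-u|^2\le1-\beta/200,\qquad|\zeta(u)-u_j|^2\ge1+\beta/200.\tag{9}$$

Given $\theta\in[\theta_0,1/10]^T$, call the following points *posts*:

(a) the points $\xi+\zeta(u)$, where $\xi\in T$ and $u$ ranges over a $\sigma$-net, of size at most $C\sigma^{1-d}$, in the set of far vectors at $\xi$;

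(b) the points $\xi\pm\theta_\xi v_\xi$, where $\xi\in T$;

(c) the points of $\mathbb Z^d$ at distance at least 3 from $T$.

Let $S$ be a finite nonempty subset of the sphere $\partial B(0,\sigma)$, chosen below. Let $Z$ be the union of the sets $z+S$ over all posts $z$. We check (i)–(iii) for every $\theta$, and then choose $\theta$ to obtain (iv).

(i) The gates adjacent to $\xi$ are within $\sigma$ of the points $\xi+u_j$. The posts (a) at $\xi$ are separated from these points by (9), and the posts (b) are at distance at least $\sqrt{1+\theta_0^2}$ from them. All other gates are at distance at least $\sqrt3-1/5$ from these posts. The posts (c) are at distance at least $2-\sigma$ from all gates. Since $\sigma$ is small in terms of $\beta$ and $\theta_0$, every post is at distance at least $1+3\sigma$ from every gate. This gives (i).

(ii) For $x$ as in (ii), the direction $u$ of $x-\xi$ satisfies $|u-u_j|\ge r_0/\sqrt d-2\sigma$, so it is far. By (9), some guard is within distance $\sqrt{1-\beta/200}+3\sigma<1$ of $x$.

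(iii) Every site is within distance $4+\sqrt d$ of a post. So the Voronoi cell of a guard $z+s$ lies in $B(z,5+\sqrt d)$. It also lies in the cone, with apex $z$, of sites for which $z+s$ is a nearest point of $z+S$. If $S$ is dense enough in the sphere, every such truncated cone has volume less than $\alpha$.

(iv) Let $M_\xi(\theta)$ be the volume of the territory of $\xi\in T$ under $\psi_{R_1}$. It depends on finitely many coordinates of $\theta$. It is continuous in them, by bounded convergence, because bisecting hyperplanes are null.

If $\theta_\xi=1/10$, then all other centers are at distance at least $1/10-\sigma$ from $\xi$. Hence $M_\xi(\theta)\ge\mathcal LB(0,1/25)>\alpha$, as $r_0$ is small.

If $\theta_\xi=\theta_0$, then a site $x$ in the territory of $\xi$ lies in $B(\xi,2)$ and is closer to $\xi$ than to the guards $\xi\pm\theta_0v_\xi+s$, $s\in S$. For $\sigma\le\theta_0^2/4$, this gives
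$$2\theta_0|(x-\xi)\cdot v_\xi|\le(\theta_0+\sigma)^2+4\sigma\le5\theta_0^2.$$
So the territory lies in a slab of width $5\theta_0$ within $B(\xi,2)$. Hence $M_\xi(\theta)<\alpha$, as $\theta_0$ is small.

Consider the map that replaces each $\theta_\xi$ by the point of $[\theta_0,1/10]$ nearest to $\theta_\xi+\alpha-M_\xi(\theta)$. It is a continuous self-map of the compact convex set $[\theta_0,1/10]^T$, with the product topology. By the Schauder–Tychonoff theorem it has a fixed point. At a fixed point, $M_\xi<\alpha$ would force $\theta_\xi=1/10$, and $M_\xi>\alpha$ would force $\theta_\xi=\theta_0$. Both were excluded above, so $M_\xi=\alpha$ for all $\xi\in T$. □

**4. Tail bounds.** In this section we prove Theorem 3. We use two identities from [5] (Lemma 16 and Proposition 20 there). With $\mathbf E^*$ denoting the Palm expectation,
$$\mathbf P(X<r)=\lambda\,\mathbf E^*\gamma_0(\Psi,r),\qquad\mathbf P(X=\infty)=(1-\lambda\alpha)^+.\tag{10}$$

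Fix $r$ and write $B=B(0,r/2)$. For an allocation $\psi$ to $\Xi$, define
$$A(\psi)=\sum_{\xi\in\Xi\cap B}[\alpha-\gamma_\xi(\psi,r)],\qquad U(\psi)=\mathcal L\{x\in B:|x-\psi(x)|\ge r\}.$$
These are the appetite and the volume in $B$ that remain unused at distance $r$.

LEMMA 11 (Segregation). *If $\psi$ is stable, then $A(\psi)=0$ or $U(\psi)=0$.*

PROOF. Otherwise $B$ contains a center $\xi$ with $\gamma_\xi(\psi,r)<\alpha$ and a site $x$ with $|x-\psi(x)|\ge r$. Since $|x-\xi|<r$, the site $x$ desires $\xi$ and $\xi$ covets $x$. □

LEMMA 12 (One extra center). *One can choose a stable allocation $\psi_\Xi$ for each discrete $\Xi$ so that $f(\Xi):=A(\psi_\Xi)-U(\psi_\Xi)$ is measurable, is nondecreasing in $\Xi$, and satisfies*
$$0\le D_zf(\Xi):=f(\Xi\cup\{z\})-f(\Xi)\le\alpha\qquad\text{for all }z.$$

PROOF. For finite $\Xi$, take $\psi_\Xi=\psi_\Xi^{\rm GS}$. Let $z\notin\Xi$, and let $\psi,\psi'$ be the allocations to $\Xi$ and $\Xi\cup\{z\}$. Define a measure $\nu$ as the sum of

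- an atom of mass $\alpha-\gamma_z(\psi',r)$ at $z$;
- an atom of mass $\gamma_\xi(\psi,r)-\gamma_\xi(\psi',r)$ at each $\xi\in\Xi$;
- Lebesgue measure on $\{x:|x-\psi'(x)|<r\le|x-\psi(x)|\}$.

By Lemma 6(ii), $\nu$ is nonnegative and $D_zf(\Xi)=\nu(B)$. The same lemma shows that the third part has total mass
$$\sum_{\xi\in\Xi\cup\{z\}}\gamma_\xi(\psi',r)-\sum_{\xi\in\Xi}\gamma_\xi(\psi,r).$$
Hence $\nu(\mathbb R^d)=\alpha$, which proves the lemma for finite sets.

For general $\Xi$, let $\psi_n$ be the allocation to $\Xi\cap B(0,n)$. By Lemma 6(ii), for a.e. $x$ the distances $|x-\psi_n(x)|$ are nonincreasing. Since $\Xi$ is discrete and a.e. site is equidistant from no two centers, $\psi_n(x)$ is eventually constant for a.e. $x$. Let $\psi_\Xi(x)$ be this value, and put $\psi_\Xi=\Delta$ on the exceptional null set.

By bounded convergence, $\gamma_\xi(\psi_n,s)\to\gamma_\xi(\psi_\Xi,s)$ for each finite $s$. So $\psi_\Xi$ is an allocation. If $x$ desires $\xi$ under $\psi_\Xi$, it does so under $\psi_n$ for all large $n$. Then $\xi$ is sated under $\psi_n$, with its territory in the closed ball of radius $|x-\xi|$ about $\xi$. Both properties pass to the limit, so $\psi_\Xi$ is stable.

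Finally, $f(\Xi\cap B(0,n))\to f(\Xi)$ by bounded convergence. The remaining assertions therefore follow from the finite case. □

By almost sure uniqueness ([5], Theorem 3), $\psi_\Pi$ agrees with $\Psi$ a.e., almost surely. Also $|f(\Pi)|\le\alpha\,\#(\Pi\cap B)+V_r$, so $f(\Pi)$ is square integrable.

PROPOSITION 13 (Mean and variance). *For every intensity $\lambda$,*
$$\mathbf Ef(\Pi)=(\lambda\alpha-1)V_r,\qquad\operatorname{Var}f(\Pi)\le\lambda\alpha^2V_r.$$

PROOF. By translation invariance,
$$\mathbf EA(\Psi)=\lambda V_r[\alpha-\mathbf E^*\gamma_0(\Psi,r)],\qquad\mathbf EU(\Psi)=V_r\,\mathbf P(X\ge r).$$
The formula for the mean follows from (10).

Let $\Pi'$ be an independent Poisson process of intensity $h>0$, and let $W$ be a bounded Borel set. We apply the formula for the mean at intensities $\lambda+h$ and $\lambda$. We then use monotonicity of $f$, and keep only the event that $\Pi'$ has exactly one point in $W$. This gives
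$$h\alpha V_r=\mathbf E[f(\Pi\cup\Pi')-f(\Pi)]\ge\mathbf E[f(\Pi\cup(\Pi'\cap W))-f(\Pi)]\ge he^{-h\mathcal LW}\int_W\mathbf ED_zf(\Pi)\,dz.$$
Divide by $h$, let $h\downarrow0$, and let $W\uparrow\mathbb R^d$. We obtain
$$\int_{\mathbb R^d}\mathbf ED_zf(\Pi)\,dz\le\alpha V_r.\tag{11}$$

The Poincaré inequality ([8], Theorem 18.7) states that a square-integrable function $f$ of a Poisson process with intensity measure $\mu$ has variance at most $\int\mathbf E(D_zf)^2\,\mu(dz)$. Here $\mu=\lambda\mathcal L$, and $(D_zf)^2\le\alpha D_zf$ by Lemma 12. So (11) gives the variance bound. □

PROOF OF THEOREM 3. Write $f=f(\Pi)$. By Lemma 11, $U(\Psi)$ is the negative part of $f$. Therefore
$$V_r\,\mathbf P(X\ge r)=\tfrac12(\mathbf E|f|-\mathbf Ef)\le\tfrac12\left(\sqrt{(\mathbf Ef)^2+\operatorname{Var}f}-\mathbf Ef\right).$$
Insert Proposition 13, divide by $V_r$, and subtract the value of $\mathbf P(X=\infty)$ given in (10). □

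**5. Stable matching.** We now adapt the argument to two colors. Consider independent red and blue Poisson processes, of intensities $\lambda_1$ and $\lambda_2$. Almost surely, no two pairs of points have the same length, and there is no *descending chain*, that is, no infinite sequence of points with strictly decreasing consecutive distances (see [7], Section 2). Both properties persist almost surely when a point is added at a fixed location, for a.e. location.

In such a configuration, the stable matching obeys the following rule: a red–blue pair is matched if and only if no shorter red–blue pair that shares a point with it is matched. An infinite sequence of ever shorter pairs, each meeting the previous one, would contain a descending chain. So by König's lemma the rule determines the status of each pair from finitely many points. We use it to define the matching for all $\lambda_1,\lambda_2$.

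PROOF OF THEOREM 5. Call a point *free* if it has no partner at distance less than $r$. Let $f$ be the number of free red points in $B=B(0,r/2)$, minus the number of free blue points in $B$.

The pairs matched at distance less than $r$ form a translation-invariant partial matching. Its red and blue points have equal intensities ([7], Proposition 7), so $\mathbf Ef=(\lambda_1-\lambda_2)V_r$.

We claim that adding a red point increases $f$ by 0 or 1. By the preceding remarks, it suffices to check this for finite configurations. There the rule amounts to scanning the red–blue pairs of length less than $r$ in increasing order, and matching a pair when both its points are still available.

Run this scan with and without the extra point. We show by induction that, at every stage, the enlarged system has either exactly one additional available red point or exactly one fewer available blue point, and otherwise agrees with the original. The two scans act differently only on a pair consisting of the discrepant point and an available point of the opposite color. That pair is matched in exactly one system, and the discrepancy moves to its other endpoint, changing from one type to the other. This proves the claim. By symmetry, adding a blue point decreases $f$ by 0 or 1.

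Passing to the limit from finite configurations, $f$ is nondecreasing in the red process and nonincreasing in the blue process. The proof of (11) now applies to each color, and gives $\int\mathbf E|D_zf|\,dz\le V_r$ for each. At $\lambda_1=\lambda_2=1$, the Poincaré inequality on $\mathbb R^d\times\{\text{red},\text{blue}\}$ yields $\mathbf Ef^2\le2V_r$.

By stability, the free points in $B$ all have the same color. Hence
$$2V_r\,\mathbf P^*(Y\ge r)=\mathbf E|f|\le\sqrt{2V_r}.$$
For $d=2$, the statement about moments follows from this bound and from $\mathbf E^*Y=\infty$ ([7], Theorem 2). □

**Open problems.**

(i) *Higher dimensions.* Is $\mathbf EX^{d/2}=\infty$ in the critical Poisson model for $d\ge3$? Is the same true of $Y$?

(ii) *Pointwise bounds.* In the critical planar model, is $\mathbf P(X>r)\ge c/r$ for all large $r$?

(iii) *Radii.* Does the radius of a typical territory in the critical Poisson model also have tail $O(r^{-d/2})$?
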